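# MODULAR STRUCTURE AND ANGULAR MOMENTUM IN POINCARÉ COVARIANT QUANTUM FIELD THEORY

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** The Bisognano-Wichmann theorem is proved for Poincaré covariant local nets in space-time dimension $d\ge3$ under one assumption: the local vectors of some double cone lie in the domain of $e^{\kappa|L|-\beta H}$ for some $\kappa,\beta>0$, where $H$ is the energy and $L$ is a component of the angular momentum. The assumption is also necessary, and it holds automatically in conformal theories. It is sharp, as $|L|$ cannot be replaced by $|L|^\alpha$ for any $\alpha<1$. The examples which show this satisfy energy nuclearity and the split property. Hence the split property implies neither the Bisognano-Wichmann property nor essential duality. A second family of examples shows that the split property and essential duality together are still insufficient.

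## Introduction

A net $\mathcal O\to\mathcal R(\mathcal O)$ of von Neumann algebras on the Minkowski space has the Bisognano-Wichmann property if the vacuum modular group of each wedge algebra is the rescaled group of boosts of that wedge,
$$\Delta_W^{it}=U(\Lambda_W(-2\pi t)).$$
Essential duality, $\mathcal R(W')=\mathcal R(W)'$, is a consequence, and so are the PCT and spin-statistics theorems [13]. The property was discovered for nets generated by Wightman fields [2].

Brunetti, Guido and Longo [5] derived it, by means of Borchers' theorem [3], for all conformally covariant nets; see [21] for a recent Lie-theoretic version. For Poincaré covariant nets they needed two hypotheses: the split property, and the geometric action of the modular groups on the local algebras. Later the property was obtained from asymptotic completeness, for massive particles of finite multiplicity [22] and for certain massless particles [10], and from an algebraic condition on the Poincaré representation [20]. Necessary and sufficient conditions were given by Borchers [4] and by Guido and Longo [14]. Both concern the continuation of the boosts to the imaginary rapidity $i\pi$, which is the one appearing in the conclusion.

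Some hypothesis is needed, because of infinite-component fields [23, 24]; see also [5, 18, 20]. In these examples there is a non-compact group of internal symmetries, which the split property excludes [9]. It has therefore been expected that the split property alone implies the Bisognano-Wichmann property, see [18, Sect. 10.3] and the discussion in [20].

The purpose of this paper is to identify the phase space condition that is really responsible for the property, and to settle this expectation.

Classically, a system of radius $r$ and energy $E$ has angular momentum at most $rE$. A weak quantum version of this bound is
$$\mathcal R(\mathcal O)\Omega\subset{\rm Dom}\big(e^{\kappa|L|-\beta H}\big)\quad\text{for some }\kappa,\beta>0.\tag{AM}$$
We shall show that, for $d\ge3$, the validity of (AM) for a single double cone is equivalent to the Bisognano-Wichmann property (Theorem 2.3). The condition involves only one rotation group, and $\kappa$ may be arbitrarily small. It can be checked directly for conformal nets, so the theorem of [5] is a special case in these dimensions.

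We shall then show that the expectation about the split property is false. For each $d\ge3$ and $\alpha<1$ there is an additive Poincaré covariant net which satisfies the time-slice axiom, energy nuclearity, the split property and (AM) with $|L|^\alpha$ in place of $|L|$, but which violates essential duality (Theorem 3.4). There is also a split net which satisfies essential duality and does not have the Bisognano-Wichmann property (Theorem 4.1). We do not decide whether the split property suffices when Haag duality is assumed for double cones.

Several ideas come from earlier work. The use of locality in Lemma 2.2 follows Jost's proof of the PCT theorem [25], and holomorphic orbit maps are used to construct Bisognano-Wichmann nets in [12]. Our examples are subnets of infinite-component free fields. They combine the mechanism by which Yngvason [26] violated essential duality in models without Lorentz covariance with the use of high derivatives to suppress low energies, as in Lutz's model [19].

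## 1. Poincaré covariant nets, general setting

*Geometrical preliminaries.* Let $M=\mathbf R^d$, $d\ge3$, with signature $(+,-,\dots,-)$, standard basis $e_0,\dots,e_{d-1}$ and open future cone $V_+$. Double cones and wedges are the Poincaré transforms of
$$\mathcal O_r=\{|x_0|+|\vec x|<r\},\qquad W_1=\{x_1>|x_0|\}.$$
The boosts of $W_1$ are normalized by $\Lambda(t)e_1=e_0\sinh t+e_1\cosh t$, and $\Lambda_W$ is defined by covariance. The rotations of the $(x_1,x_2)$-plane are denoted by $R(\theta)$. The same symbols denote the lifted one-parameter groups.

*Local nets.* A *net* is an isotonous, local map $\mathcal O\to\mathcal R(\mathcal O)$ from double cones to von Neumann algebras on a Hilbert space $\mathcal H$. It is covariant under a continuous positive energy representation $U$ of the universal covering of $\mathcal P_+^\uparrow$, and there is an invariant unit vector $\Omega$ which is cyclic for every $\mathcal R(\mathcal O)$. The algebra $\mathcal R(W)$ is generated by the $\mathcal R(\mathcal O)$ with $\mathcal O\subset W$. We write
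$$U(x)=e^{iP\cdot x},\quad H=P\cdot e_0,\quad U(\Lambda(t))=e^{itK},\quad U(R(\theta))=e^{i\theta L}.$$
For $y\in\overline V_+$ the operator $U(x+iy)$ is a contraction. Scalar products are linear in the second argument.

*Standard subspaces.* For a closed real subspace $\mathsf H$ of a complex Hilbert space, $\mathsf H'$ is the symplectic complement. We use the following facts [1, 3, 17].

**(S1)** A cyclic closed real subspace of a standard subspace $\mathsf H$ which is invariant under $\Delta_{\mathsf H}^{it}$ equals $\mathsf H$.

**(S2)** Let $\mathsf H$ be standard and mapped into itself by the translations in $\overline W$, in a positive energy representation. By Borchers' theorem, real bounded Borel functions of the mass commute with the modular objects of $\mathsf H$, so they map $\mathsf H$ into itself.

**(S3)** The map from $\mathsf H$ to its Weyl algebra $\mathcal R(\mathsf H)$ on Fock space is injective, and $\mathcal R(\mathsf H)'=\mathcal R(\mathsf H')$. If $\mathsf H$ is cyclic, the vacuum is cyclic for $\mathcal R(\mathsf H)$. If $\mathsf H$ is standard, the modular group of $\mathcal R(\mathsf H)$ is $\Gamma(\Delta_{\mathsf H}^{it})$.

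*Separately holomorphic functions.* Let $E_\rho$, $\rho>1$, be the open ellipse with foci $\pm1$ whose semi-axes have sum $\rho$. The next lemma is a classical argument of Bernstein. Functions may take values in a Hilbert space.

**1.1 Lemma.** *(i) Let $f$ be continuous on $[-1,1]^3$. Suppose that in each variable, the other two being real, $f$ extends holomorphically to $E_\rho$ with a uniform bound. Then $f$ extends holomorphically to $(E_{\rho^{1/3}})^3$.*

*(ii) Let $S\subset\mathbf C$ be a domain, $D\subset S$ a closed disc and $S_0$ a relatively compact open subset of $S$. There is $\vartheta\in(0,1]$ with the following property. Let $h(\sigma,t)$ be bounded and continuous on $S\times[-1,1]$ and holomorphic in $\sigma$. If $h(\sigma,\cdot)$ extends holomorphically to $E_\rho$, with a uniform bound for $\sigma\in D$, then $h$ extends holomorphically to $S_0\times E_{\rho^\vartheta}$.*

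**Proof.** The $k$-th Chebyshev polynomial is bounded by $\rho^k$ on $E_\rho$. The $k$-th Chebyshev coefficient of a function holomorphic and bounded by $C$ on $E_\rho$ is at most $2C\rho^{-k}$.

In (i) the triple coefficients are thus $O(\rho^{-\max k_i})$, hence $O(\rho^{-(k_1+k_2+k_3)/3})$. In (ii) the coefficients $h_k(\sigma)$ are holomorphic and uniformly bounded on $S$, and are $O(\rho^{-k})$ on $D$. By the two-constants theorem they are $O(\rho^{-\vartheta k})$ on $S_0$, where $\vartheta$ depends only on $S,D,S_0$. In both cases the series converges in the stated domain. ∎

We also need the Malgrange-Zerner theorem [11]. Suppose a bounded continuous function on $\mathbf R^N$ has, in each variable separately, a bounded continuous extension holomorphic in $0<{\rm Im}\,w_i<c$. Then it has an extension with the same bound, holomorphic in $\{{\rm Im}\,w_i>0,\ \sum{\rm Im}\,w_i<c\}$ and continuous up to $\mathbf R^N$.

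## 2. Angular momentum and the Bisognano-Wichmann theorem

In this section we prove that (AM) characterizes the Bisognano-Wichmann property. The starting point is that a strongly boosted rotation with a small complex angle is close to a null rotation with a large complex parameter. A small enough double cone stays inside $\mathcal O$ under such boosts.

**2.1 Lemma.** *Assume (AM) for a double cone $\mathcal O\ni0$, and let $\rho>1$. There are a double cone $\mathcal O_0\ni0$, a number $b>0$ and a unitary $Z$, representing an element of the kernel of the covering map, with the following property. For $\psi\in\mathcal R(\mathcal O_0)\Omega$ the function $t\to e^{-bH}e^{itK}\psi$ has a bounded holomorphic extension $F_\psi$ to $E_\rho$, and*
$$F_\psi(t+2\pi i)=ZF_\psi(t)\qquad\text{if }t,\ t+2\pi i\in E_\rho.\tag{2.1}$$

**Proof.** By the closed graph theorem, $\|e^{\kappa|L|-\beta H}A\Omega\|\le C\|A\|$ for $A\in\mathcal R(\mathcal O)$.

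Identify the Lorentz group of $(x_0,x_1,x_2)$ with $PSL(2,\mathbf R)\subset PGL(2,\mathbf C)$, so that
$$\Lambda(t)=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad R(\theta)=\begin{pmatrix}\cos\frac\theta2&\sin\frac\theta2\\-\sin\frac\theta2&\cos\frac\theta2\end{pmatrix}.$$
For $\mu>1$ put $\theta(z)=2\arctan(z/\mu)$. In $PGL(2,\mathbf C)$ we have
$$n_\mu(z)\equiv\begin{pmatrix}1&z\\-z/\mu^2&1\end{pmatrix}=\Lambda(\log\mu)R(\theta(z))\Lambda(-\log\mu),$$
$$\bar n_\mu(z)\equiv\begin{pmatrix}1&-z/\mu^2\\z&1\end{pmatrix}=\Lambda(-\log\mu)R(-\theta(z))\Lambda(\log\mu).$$
Set $\Phi_\mu(z)=n_\mu(z_1)\bar n_\mu(z_2)n_\mu(z_3)R(-\pi)$. The limit map $\Phi_\infty$ is locally biholomorphic where $z_2\ne0$, and
$$\Phi_\infty(\lambda,-\lambda^{-1},\lambda)={\rm diag}(\lambda,\lambda^{-1}).$$
We apply the implicit function theorem, with parameter $\mu^{-2}$, along the compact annulus $e^{-\rho}\le|\lambda|\le e^\rho$. For large $\mu$ it gives a function $z(\lambda)$, holomorphic near the annulus and real for real $\lambda$, such that
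$$\Phi_\mu(z(\lambda))={\rm diag}(\lambda,\lambda^{-1}),\qquad|z_i(\lambda)|<N\equiv e^\rho+1.$$
Fix $\mu>27N$ so large that this holds and that $|\theta(z)|<\kappa$ for $|z|\le27N$.

For $z\in[-N,N]^3$, lift $\Phi_\mu(z)$ continuously to the covering group and put
$$f(z)=e^{-bH}U(\Phi_\mu(z))\psi.$$
As a function of one variable $z_i$, this has the form
$$\big[e^{-bH}U(g_1)e^{\beta H}\big]\;e^{\pm i\theta(z_i)L-\beta H}\;U(g_2)\psi,$$
where $g_1,g_2$ range in a compact set of Lorentz transformations. By the spectrum condition we can choose $b$ so that the bracket is always a contraction. We can also choose $\mathcal O_0$ so that $g_2\mathcal O_0\subset\mathcal O$ for all these $g_2$. Then $f$ extends in each variable to $|z_i|<27N$, with a uniform bound. Since $E_3$ contains the closed unit disc, Lemma 1.1(i) extends $f$ to a neighborhood of the polydisc $|z_i|\le N$.

For real $\lambda$, the element $\Phi_\mu(z(\lambda))$ is a lift of $\Lambda(2\log|\lambda|)$. Choose the lift of $\Phi_\mu$ so that it is the canonical one for $\lambda>0$. For $\lambda<0$ it then differs from the canonical one by a fixed element of the kernel; let $Z$ represent that element. Thus $f(z(-\lambda))=Zf(z(\lambda))$ for $\lambda>0$, hence on the whole annulus. Take $F_\psi(t)=f(z(e^{t/2}))$. ∎

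**2.2 Lemma.** *Assume (AM) for a double cone containing the origin. There is a double cone $\mathcal O_*\subset W_1$ such that $\mathcal R(\mathcal O_*)\Omega\subset{\rm Dom}(e^{-\pi K/2})$ and*
$$(e^{-\pi K/2}\xi,\,e^{itK}e^{-\pi K/2}\xi')\in\mathbf R,\qquad\xi,\xi'\in\mathcal R(\mathcal O_*)_{sa}\Omega,\quad t\in\mathbf R.$$

**Proof.** Let $\vartheta$ be the exponent of Lemma 1.1(ii) for
$$S=\{0<{\rm Im}\,\sigma<2\pi\},\quad D=\{|\sigma-i\pi/2|\le1/2\},\quad S_0=\{|\sigma-3\pi i/4|<2\}.$$
Note that $S_0$ contains $D$ and $i\pi$. Choose $\rho$ such that $E_{\rho^\vartheta}$ contains the disc $|t|\le5$, and take $\mathcal O_0,b,Z$ from Lemma 2.1. Let $x=ae_1$, with $a\ge2b$ so large that
$$\mathcal O_0\subset W_1-x/2,\qquad\Lambda(t)\mathcal O_0\subset W_1'+x/2\quad(|t|\le1).\tag{2.2}$$
Put $\mathcal O_*=\mathcal O_0+x$, and let $\varphi,\psi\in\mathcal R(\mathcal O_0)_{sa}\Omega$.

We have ${\rm Im}\,\Lambda(u+is)x=a\sin s\,(e_0\cosh u+e_1\sinh u)$. This lies in $V_+$ for $0<s<\pi$, and in $be_0+V_+$ for $u+is\in D$. Hence
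$$\Psi(\sigma,t)=U(\Lambda(\sigma)x-ibe_0)F_\psi(t)$$
is bounded on $D\times E_\rho$ and holomorphic in $t$. For real $t$ it equals $U(\Lambda(\sigma)x)e^{itK}\psi$.

*The domain property.* Fix $\sigma\in D$ and a vector $\eta$ with bounded spectrum for $K$. The function
$$t\to(e^{-i\bar tK}\eta,\,U(\Lambda(\sigma-t)x)\psi)$$
is holomorphic for $0<{\rm Im}(\sigma-t)<\pi$ and continuous on the closed strip. It equals $(\eta,\Psi(\sigma,t))$ for $t\in[-1,1]$, hence also for $t=\sigma$. The vectors $\eta$ form a core, so
$$U(x)\psi\in{\rm Dom}(e^{i\sigma K}),\qquad e^{i\sigma K}U(x)\psi=\Psi(\sigma,\sigma),\qquad\sigma\in D.$$
In particular $U(x)\psi\in{\rm Dom}(e^{-sK})$ for $0\le s\le(\pi+1)/2$, and the same holds for $\varphi$. Therefore
$$g_{\varphi\psi}(t)=(U(x)\varphi,\,e^{itK}U(x)\psi)$$
extends holomorphically to $0<{\rm Im}\,t<\pi+1$. We must show that it is real on the line ${\rm Im}\,t=\pi$.

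*Reality.* For $t\in[-1,1]$ and $0\le{\rm Im}\,\sigma\le\pi$ put
$$h_{\varphi\psi}(\sigma,t)=(U(x)\varphi,\,U(\Lambda(\sigma)x)e^{itK}\psi).$$
If ${\rm Im}\,\sigma=\pi$, then $\Lambda(\sigma)x\in W_1'$. By (2.2), the two vectors then come from commuting selfadjoint operators, so $h_{\varphi\psi}$ is real. By Schwarz reflection it extends to a bounded function on $S\times[-1,1]$, holomorphic in $\sigma$. For $\sigma\in D$ it equals $(U(x)\varphi,\Psi(\sigma,t))$.

By Lemma 1.1(ii), $h_{\varphi\psi}$ is holomorphic on $S_0\times\{|t|<5\}$. The identities
$$g_{\varphi\psi}(\sigma)=h_{\varphi\psi}(\sigma,\sigma),\qquad h_{\varphi\psi}(\sigma,u-i\pi)=h_{Z\varphi,\psi}(\sigma,u+i\pi)$$
hold for $\sigma\in D$ and small real $u$, the second by (2.1). By analytic continuation they hold for $\sigma$ near $i\pi$.

On ${\rm Im}\,\sigma=\pi$, reality for real $t$ gives $\overline{h_{\varphi\psi}(\sigma,t)}=h_{\varphi\psi}(\sigma,\bar t)$. Taking $\sigma=t=u+i\pi$, we obtain
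$$\overline{g_{\varphi\psi}(u+i\pi)}=g_{Z\varphi,\psi}(u+i\pi).\tag{2.3}$$
For $u=0$ and $\varphi=\psi$ this reads $\|\zeta\|^2=(Z\zeta,\zeta)$, where $\zeta=e^{-\pi K/2}U(x)\psi$. Hence $Z\psi=\psi$, and $Z=1$ by cyclicity. Now (2.3) shows that $g_{\varphi\psi}(u+i\pi)$ is real for small $u$. By analyticity it is real for all $u$. ∎

**2.3 Theorem.** *For a net in dimension $d\ge3$ the following are equivalent:*

*(i) $\Delta_W^{it}=U(\Lambda_W(-2\pi t))$ for every wedge $W$.*

*(ii) Condition (AM) holds for every double cone.*

*(iii) Condition (AM) holds for some double cone containing the origin.*

*In this case essential duality holds.*

**Proof.** The implication (ii)⇒(iii) is trivial.

(iii)⇒(i). Let $\mathsf H_0$ be the real span of the vectors $e^{itK}\xi$, with $t\in\mathbf R$ and $\xi\in\mathcal R(\mathcal O_*)_{sa}\Omega$. Its complex span is dense, boost invariant and contained in ${\rm Dom}(e^{-\pi K/2})$. It is therefore a core for $e^{-\pi K/2}$.

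It follows that $e^{-\pi K/2}\mathsf H_0$ has dense complex span. By Lemma 2.2 the scalar product is real on this space, so its closure is the fixed point space of a conjugation $J$. This $J$ commutes with $e^{itK}$, that is, $JKJ=-K$.

For $\xi\in\mathsf H_0$, the relation $Je^{-\pi K/2}\xi=e^{-\pi K/2}\xi$ now gives $Je^{-\pi K}\xi=\xi$. So $\mathsf H_0$ lies in the standard subspace $\mathsf H_1=\ker(1-Je^{-\pi K})$, whose modular operator is $e^{-2\pi K}$. By (S1), $\overline{\mathsf H_0}=\mathsf H_1$.

Thus $\mathsf H\equiv\overline{\mathcal R(W_1)_{sa}\Omega}$ contains $\mathsf H_1$, and $\mathsf H'\subset\mathsf H_1'$. The subspace $\mathsf H'$ is boost invariant, and it is cyclic by locality. By (S1) again, $\mathsf H=\mathsf H_1$, so $\Delta_{W_1}=e^{-2\pi K}$. Covariance gives (i).

Moreover $\mathcal R(W')$ is a subalgebra of $\mathcal R(W)'$ which is invariant under the modular group and has $\Omega$ as a cyclic vector. By Takesaki's theorem the two algebras coincide.

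(i)⇒(ii). Let $X_W$ be the generator of $\Lambda_W$ in the Poincaré Lie algebra. Let $\mathcal C$ be the convex cone generated by the $X_W$ with $W\supset\overline{\mathcal O}$. We claim that the time translation $e_0$ is an interior point of $\mathcal C$.

Take a wedge $W$ whose edge contains $0$, put $k=X_W$, and let $n\in W$ be a unit vector in the plane of the boost. Then $v=kn$ is a unit vector in $V_+$. For large $a$, the wedges $W-an$ and $W'+an$ contain $\overline{\mathcal O}$, and their generators are $\pm k+av$. Every unit vector $v\in V_+$ arises in this way. So $\mathcal C$ contains $V_+$, and it contains $\pm k+ce_0$ for large $c$. The claim follows, because the elements $k$ span the Lorentz algebra.

Let $l$ be the generator of $R(\theta)$. For small $\omega>0$, each of the two elements $Y=e_0\pm\omega l$ is interior to $\mathcal C$. We can therefore write $Y=\sum_{i=1}^Ny_iX_{V_i}$, where $y_i>0$, the $V_i$ are wedges containing $\overline{\mathcal O}$, and the $X_{V_i}$ span the Lie algebra. Put
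$$\Phi(t)=\exp(t_1X_{V_1})\cdots\exp(t_NX_{V_N}).$$
This map is a submersion at $0$. Hence there is a real analytic curve with $t(0)=0$, $t'(0)=y$ and $\Phi(t(s))=\exp sY$.

Let $A\in\mathcal R(\mathcal O)$. For $t\in(-\varepsilon,\varepsilon)^N$ with $\varepsilon$ small, the factors to the right of the $i$-th one keep $\mathcal O$ inside $V_i$. By (i), $U(\Phi(t))A\Omega$ then extends in each $t_i$ to the upper half-disc of radius $\varepsilon$, with bound $\|A\|$. Apply the Malgrange-Zerner theorem in the variables $w_i=\log\frac{\varepsilon+t_i}{\varepsilon-t_i}$. It gives a joint extension to all small $t$ with ${\rm Im}\,t_i>0$.

Since ${\rm Im}\,t_i(s)=(y_i+O(|s|))\,{\rm Im}\,s$, the function $s\to e^{is(H\pm\omega L)}A\Omega$ extends to an upper half-disc independent of $A$. Thus $A\Omega\in{\rm Dom}(e^{-\beta(H\pm\omega L)})$ for both signs and some $\beta>0$. This is (AM) with $\kappa=\beta\omega$. ∎

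We now verify (AM) for conformal nets, without using modular theory.

**2.4 Corollary.** *Let $d\ge3$. Suppose $U$ extends to the universal covering of the conformal group, and that conformal transformations near the identity act covariantly on each local algebra. Then (AM) holds, and hence so do the Bisognano-Wichmann property and essential duality.*

**Proof.** The conformal Lie algebra is simple, so it has a basis $Y_1,\dots,Y_n$ of conjugates of $e_0$. These are represented by positive operators. Let $A\in\mathcal R(\mathcal O_1)$ and $x=3e_1$, and let $g(t)$ be the product $\exp(t_1Y_1)\cdots\exp(t_nY_n)$ followed by the translation $x$. By locality, for small real $t$,
$$(A\Omega,U(g(t))A\Omega)=(U(g(t))A^*\Omega,A^*\Omega).$$
The left side extends to ${\rm Im}\,t_i>0$ and the right side to ${\rm Im}\,t_i<0$. By the edge-of-the-wedge theorem [25], the function is holomorphic and bounded on a complex neighborhood of $0$ independent of $A$.

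Hence, for small $\varepsilon$, Lemma 1.1(ii) applies to
$$h(\sigma,t)=(A\Omega,\,U(\Lambda(\sigma)x)e^{i\varepsilon tL}A\Omega),$$
with $S=\{0<{\rm Im}\,\sigma<\pi\}$, a small disc $D$ near $0$, and $\rho=2$. At $\sigma=i\pi/2$ we find that $(\xi,e^{i\theta L}\xi)$, where $\xi=e^{-3H/2}A\Omega$, is holomorphic in a disc around $\theta=0$ independent of $A$. Therefore $\xi\in{\rm Dom}(e^{\kappa|L|})$ for a fixed $\kappa>0$. ∎

## 3. Split nets without essential duality

We say that a net satisfies *energy nuclearity* if, for every $\mathcal O$, the maps $\Theta_\beta:A\in\mathcal R(\mathcal O)\to e^{-\beta H}A\Omega$ are nuclear and
$$\|\Theta_\beta\|_1\le\exp(\beta_0/\beta)^n,\qquad\beta>0,$$
where $\beta_0$ and $n$ may depend on $\mathcal O$. If the vacuum is unique, this implies the *split property*: there is a type I factor between $\mathcal R(\mathcal O)$ and $\mathcal R(\hat{\mathcal O})$ whenever $\overline{\mathcal O}\subset\hat{\mathcal O}$ [6].

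*Nuclearity on Fock space.* The following is a variant of the estimates in [7, 8].

**3.1 Lemma.** *Let $\mathsf H$ be a closed real subspace of a Hilbert space $\mathfrak h$, let $X$ be a bounded positive operator, and let $(f_i)_{i\ge1}$ be an orthonormal basis. Put*
$$s_i=\sup\{|(Xf_i,h)|:h\in\mathsf H,\ \|h\|\le1\},\qquad\eta=4\sum_{i>n}s_i.$$
*Assume $\eta<1$ and, if $n>0$, also $\|X\|<1-\eta$. Then the map $A\in\mathcal R(\mathsf H)\to\Gamma(X)A\Omega$ is defined and nuclear, with nuclear norm at most*
$$(1-\eta)^{-1}\Big(1-\frac{\|X\|}{1-\eta}\Big)^{-n}.$$

**Proof.** Write $\phi(b)=a(b)+a^*(b)$, so that $2a(b)=\phi(b)+i\phi(ib)$. Let $E$ be the real orthogonal projection onto $i\mathsf H$, and put $2c(b)=\phi(Eb)+i\phi(Eib)$.

Since $1-E$ projects onto $\mathsf H'$, the operator $a(b)-c(b)$ commutes with $A$ as a form on finite-particle vectors. The derivations ${\rm ad}\,\phi(b)$ commute with each other. So, for a $k$-particle vector $\Phi$,
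$$(a^*(b_1)\cdots a^*(b_l)\Phi,A\Omega)=(\Phi,[c(b_1),[\dots,[c(b_l),A]\dots]]\Omega).$$
On vectors with at most $j$ particles, $c(Xf_i)$ and its adjoint have norm at most $2s_i\sqrt{j+1}$.

Let $\Phi_{\mu\nu}$ be the occupation number basis, where $\mu$ refers to the modes $i\le n$ and $\nu$ to the others. Put $k=|\mu|$ and $l=|\nu|$. Expanding the commutator into $2^l$ terms, we get
$$|(\Gamma(X)\Phi_{\mu\nu},A\Omega)|\le\|X\|^k(4s)^\nu\Big(\frac{(k+l)!}{k!\,\nu!}\Big)^{1/2}\|A\|\le\|X\|^k(4s)^\nu\frac{(k+l)!}{k!\,\nu!}\|A\|.$$
The sum over $\nu$ of the last coefficient is $\|X\|^k(1-\eta)^{-k-1}$. Summing over $\mu$ gives the bound. ∎

**3.2 Proposition.** *Let $\mathcal O\to\mathsf H(\mathcal O)$ be a local, Poincaré covariant net of cyclic real subspaces of $\mathfrak h$, with energy $P_0\ge1$ and angular momentum $\ell$. Suppose that for each $r$ there is $N$ such that $P_0^{-N}$ is Hilbert-Schmidt on $\mathsf H(\mathcal O_r)$. Then:*

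*(i) The second quantized net satisfies energy nuclearity and the split property.*

*(ii) Let $0<\alpha<1$, and suppose that for each $r$ the operator $e^{|\ell|^\alpha-\beta P_0}$ is bounded on $\mathsf H(\mathcal O_r)$ for some $\beta$. Then for each $\mathcal O$ we have $\mathcal R(\mathcal O)\Omega\subset{\rm Dom}(e^{|L|^\alpha-\beta H})$ for some $\beta$.*

**Proof.** The operator
$$Y=\frac{P_0-\sin P_0}{P_0^3}=\frac14\int_{-1}^1(1-|t|)^2e^{itP_0}dt$$
is bounded above and below by multiples of $P_0^{-2}$, and it maps $\mathsf H(\mathcal O_r)$ into $\mathsf H(\mathcal O_{r+1})$. So some power $Y^m$ is, on $\mathsf H(\mathcal O_r)$, a product of four Hilbert-Schmidt maps. Its singular values are then $O(i^{-2})$.

Suppose $X$ is bounded, positive and injective, and has singular values at most $Bi^{-2}$ on $\mathsf H(\mathcal O_r)$. Let $X_{\mathbf C}$ be the extension of this restriction to the complexification of $\mathsf H(\mathcal O_r)$. An eigenbasis of $X_{\mathbf C}X_{\mathbf C}^*$ satisfies $s_i\le2Bi^{-2}$.

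(i) For $X=e^{-\beta P_0}=(e^{-\beta P_0}Y^{-m})Y^m$ we may take $B=C\beta^{-2m}e^{-\beta/2}$, and we have $\|X\|\le e^{-\beta}$. For large $\beta$, apply Lemma 3.1 with $n=0$. For the remaining $\beta$, choose $n=O(\beta^{-2m-1})$ so that $\eta\le(1-e^{-\beta})/2$. Then $\|\Theta_\beta\|_1\le2\,(2/(1-e^{-\beta}))^n$. This proves energy nuclearity. The vacuum is unique because $P_0\ge1$.

(ii) Write
$$X=e^{|\ell|^\alpha-\beta P_0}=\big(e^{-(\beta-\beta_1)P_0}Y^{-m}\big)\,e^{|\ell|^\alpha-\beta_1P_0}\,Y^m,$$
with $\beta_1$ suitable for $\mathcal O_{r+m}$. The first factor tends to $0$ in norm as $\beta\to\infty$. So, for large $\beta$, Lemma 3.1 applies with $n=0$ and $\eta\le1/2$ to all the truncations $\min(X,j)$. By monotone convergence, $A\Omega\in{\rm Dom}\,\Gamma(X)$. Finally $e^{|L|^\alpha-\beta H}\le\Gamma(X)$, because $|\cdot|^\alpha$ is subadditive. ∎

*Averages on the hyperboloid.* Let $Q=\{q\in V_+:q^2=1\}$, with its invariant measure and hyperbolic distance $\delta$. For $p\in V_+$ and $q,q'\in Q$,
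$$p\cdot q'\le e^{\delta(q,q')}\,p\cdot q,\qquad\sqrt{p^2}\le p\cdot q\le2p_0q_0.\tag{3.1}$$
Moreover $\int_Q(p\cdot q)^{-2d}dq$ is bounded uniformly for $p^2\ge1$.

Given $0<\alpha<1$, fix $s>1$ with $\alpha(2s-1)<1$, and put
$$\varepsilon_k=k^{-s},\qquad c_k=(k!)^{-s}.$$
From now on, $C$ and $N$ denote constants which depend only on $d$, $s$ and the radius $r$ of the double cone considered. They may change from line to line.

For $k\ge1$ let $G_k$ be the integral operator on $Q$ whose kernel is a fixed smooth bump function of $\delta(q,q')/\varepsilon_k$, normalized to have integral one. The kernel vanishes for $\delta>\varepsilon_k$. It is bounded by $C\varepsilon_k^{1-d}$, and its gradient by $C\varepsilon_k^{-d}$. The operators $G_k$ commute with the Lorentz group and are contractions on $L^2(Q)$ and $L^\infty(Q)$.

Since $\sum\varepsilon_k<\infty$, the limits
$$B_kv=\lim_nG_{k+1}G_{k+2}\cdots G_nv,\qquad v\in C_c^\infty(Q),\quad k\ge0,$$
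exist uniformly. They are bounded by $\|v\|_\infty$, are supported in a compact set independent of $k$, and have the same integral as $v$. They satisfy $B_k=G_{k+1}B_{k+1}$.

A *test function* will be a real, compactly supported Gevrey function $f$ on $M$ of a fixed order $s'\in(1,s)$. Then $\hat f(p)=\int f(x)e^{ip\cdot x}dx$ decays like $\exp(-c|p|^{1/s'})$. We shall work with finite sums
$$\chi_k(p,q)=\sum_j\hat f_j(p)\,(B_kv_j)(q),\qquad{\rm supp}\,f_j\subset\mathcal O,\quad v_j\text{ real}.\tag{3.2}$$

We have $\chi_k=G_{k+1}\cdots G_{k+d}\,\chi_{k+d}$. The kernel of this product is bounded by $C\varepsilon_{k+1}^{1-d}$ and is supported in $\delta\le d\varepsilon_{k+1}$. On that set $(p\cdot q/p\cdot q')^{k+d}\le e^{d^2}$, by (3.1). Hence, for $p\in V_+$,
$$|(p\cdot q)^k\chi_k(p,q)|\le C(k+1)^N(p\cdot q)^{-d}\,\big\|(p\cdot q)^{k+d}\chi_{k+d}(p,\cdot)\big\|_2,\tag{3.3}$$
where $\|\cdot\|_2$ is the norm of $L^2(Q)$ in the variable $q$.

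*Cauchy data.* Let $f$ be a test function supported in $\mathcal O_r$. For $p^2=m^2$ we can write
$$\hat f(p)=\mathcal D^0(m,\vec p)+p_0\,\mathcal D^1(m,\vec p),$$
by taking even and odd parts in $p_0$. The functions $\mathcal D^i$ are entire, and they are even and of exponential type at most $r$ in $m$. They are Fourier transforms of Cauchy data for the Klein-Gordon equation, supported in $|\vec x|\le r$. Put
$$\|\mathcal D_f(m)\|^2=\int\big(|\mathcal D^0|^2+|\mathcal D^1|^2\big)(1+\vec p^{\,2})^{-1/2}d\vec p.$$
For $m\ge1$ we have
$$\|\mathcal D_f(m)\|^2\le m\int_{p^2=m^2,\ p_0>0}|\hat f(p)|^2\frac{d\vec p}{p_0},\tag{3.4}$$
$$|\hat f(p)|\le C|p|^2e^{(r+1)|{\rm Im}\,p|}\|\mathcal D_f(m)\|,\qquad p\in\mathbf C^d,\ p^2=m^2.\tag{3.5}$$
For (3.4), note that ${\rm Re}\,\overline{\mathcal D^0}\mathcal D^1$ is odd in $\vec p$, since $f$ is real. For (3.5), pair the Cauchy data in $H^{-1/2}$ with a cut-off exponential.

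*The model.* Let $\mathfrak k=\bigoplus_{k\ge0}L^2(Q\times Q)$, with variables $(p,q)$. Let $u_0$ be the scalar representation of mass one, acting on $p$, and let $u_1$ be the natural action of the Lorentz group on $q$. Put $u(a,\Lambda)=u_0(a,\Lambda)u_1(\Lambda)$.

Let $\mathsf K(W)$ be the wedge subspace of the free scalar field, tensored with the real square summable functions of $(k,q)$. By [2], $\mathsf K(W)'=\mathsf K(W')$, and the modular group of $\mathsf K(W)$ is $u_0(\Lambda_W(-2\pi t))$.

With each family (3.2) we associate the vector $\psi\in\mathfrak k$ given by
$$\psi_k(p,q)=c_k\,(ip\cdot q)^k\chi_k(p,q).\tag{3.6}$$
Its norm is finite because $\sum_kc_k(Cp_0)^k$ grows at most like $\exp(C'p_0^{1/s})$, and $s'<s$. Let $\mathsf H(\mathcal O)$ be the closure of the set of these vectors. Let $\mathfrak h$ be the closed complex span of all the $\mathsf H(\mathcal O)$.

The net $\mathsf H$ is $u$-covariant. It is local because $\mathsf H(\mathcal O)\subset\mathsf K(W)$ for $\mathcal O\subset W$. Gevrey partitions of unity show that it is additive. By the Reeh-Schlieder argument, each $\mathsf H(\mathcal O)$ is then cyclic in $\mathfrak h$.

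Finally, $\psi$ depends only on the restrictions of the $\hat f_j$ to the mass shell. The usual cut-off argument for the Klein-Gordon equation, with Gevrey cut-offs, therefore gives the time-slice axiom.

**3.3 Lemma.** *For each $r$ there are $N$ and $\beta$ such that, on $\mathsf H(\mathcal O_r)$, the operator $P_0^{-N}$ is Hilbert-Schmidt and $e^{|\ell|^\alpha-\beta P_0}$ is bounded.*

**Proof.** Let $\psi$ be as in (3.6), with $\mathcal O=\mathcal O_r$. For fixed $q$, the function $\psi_k(\cdot,q)$ is the Fourier transform of a test function supported in $\mathcal O_r$. Let $n_k(q)$ be its norm in $L^2(Q)$. By (3.4) and (3.5), on the complex quadric $p^2=1$,
$$|\psi_k(p,q)|\le C|p|^2e^{(r+1)|{\rm Im}\,p|}n_k(q),\qquad\sum_k\|n_k\|_2^2=\|\psi\|^2.\tag{3.7}$$

*Division by $(p\cdot q)^k$.* Let $k\ge1$. After a rotation, $q$ lies in the $(0,1)$-plane with $q_1\ge0$. In the coordinates $p^\pm=p_0\pm p_1$ we have $2p\cdot q=q^+p^-+q^-p^+$, where $q^+\ge q_0$ and $q^-\le1$.

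Given $p$, consider the complex curve in the quadric obtained by varying only $p^-$ and $p_2$. Let $z$ be the variable value of $p^-$. The part of the curve where
$$|z|\le k+|p^+|+|p^-|$$
is compact and contains $p$. Its points $p'$ satisfy $|p'|\le C(k+|p|)$, and its boundary points satisfy $|p'\cdot q|\ge kq_0/2$. Apply the maximum principle to $\chi_k(\cdot,q)$ on this set, and use (3.7). We get
$$\|q_0^k\chi_k(p,\cdot)\|_2\le C^{k+1}(k!)^{s-1}e^{C|p|}\|\psi\|,\qquad p\in\mathbf C^d,\ p^2=1.\tag{3.8}$$
For $k=0$ this follows directly from (3.7).

*The Hilbert-Schmidt property.* Let $p\in Q$. By (3.7), $\|\psi_k(p,\cdot)\|_2\le Cp_0^2\|\psi\|$ for all $k$. By (3.8) and (3.1),
$$\|\psi_k(p,\cdot)\|_2\le C\frac{(Cp_0)^k}{k!}e^{Cp_0}\|\psi\|,$$
which is at most $2^{-k}\|\psi\|$ when $k\ge C'p_0$.

We insert these bounds in (3.3), using $c_k/c_{k+d}\le C(k+1)^N$. This gives $|\psi_k(p,q)|\le b_k(p,q)\|\psi\|$, where the functions $b_k$ do not depend on $\psi$ and
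$$\sum_k\int_Qb_k(p,q)^2dq\le Cp_0^N.$$
For a real orthonormal basis $\psi^{(j)}$ of $\mathsf H(\mathcal O_r)$ made of vectors (3.6), Bessel's inequality gives $\sum_j|\psi_k^{(j)}(p,q)|^2\le2b_k(p,q)^2$. Integration proves the first assertion.

*Angular momentum.* Write $\ell=\ell_p+\ell_q$, and note that $\ell$ commutes with $p\cdot q$. The operator $\ell_q$ commutes with the $G_m$ and is given by a vector field of length at most $q_0$. By (3.1) and the Schur test,
$$\|q_0^{m-1}\ell_qG_m\,q_0^{-m}\|\le C\varepsilon_m^{-1}=Cm^s.$$
Since $\ell_q^j\chi_k=(\ell_qG_{k+1})\cdots(\ell_qG_{k+j})\chi_{k+j}$, the bound (3.8) yields
$$\|q_0^k\ell_q^j\chi_k(p,\cdot)\|_2\le C^{k+j+1}\frac{((k+j)!)^{2s-1}}{(k!)^s}\,e^{C|p|}\|\psi\|$$
on the complex quadric. By Cauchy's estimate for complex rotations of $p$, applying $\ell_p^i$ costs a further factor $i!$ and a larger $C$. We now use $(k+j)!\le2^{k+j}k!\,j!$ and obtain, for $p\in Q$,
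$$\|(\ell^n\psi)_k(p,\cdot)\|_2\le C^{n+1}(n!)^{2s-1}\frac{(Cp_0)^k}{k!}e^{Cp_0}\|\psi\|.$$
So for large $\beta$ we have $\|\ell^ne^{-\beta P_0}\psi\|\le C^{n+1}(n!)^{2s-1}\|\psi\|$ for all $n$. Since $\alpha(2s-1)<1$, the second assertion follows. ∎

**3.4 Theorem.** *For every $d\ge3$ and $0<\alpha<1$ there is an additive net, covariant under $\mathcal P_+^\uparrow$, with a unique vacuum and a mass gap, such that:*

*(i) The time-slice axiom, energy nuclearity and the split property hold.*

*(ii) For every $\mathcal O$ there is $\beta$ with $\mathcal R(\mathcal O)\Omega\subset{\rm Dom}(e^{|L|^\alpha-\beta H})$.*

*(iii) $\mathcal R(W')\ne\mathcal R(W)'$ for every wedge $W$.*

*In particular the Bisognano-Wichmann property fails, and the modular groups of the wedges do not act geometrically on the net.*

**Proof.** Let $\mathcal R(\mathcal O)=\mathcal R(\mathsf H(\mathcal O))$, acting on the Fock space over $\mathfrak h$. The time-slice axiom was noted above. The rest of (i), and (ii), follow from Lemma 3.3 and Proposition 3.2.

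Suppose that duality holds for one wedge. By covariance and (S3), $\mathsf H(W)'=\mathsf H(W')$ in $\mathfrak h$ for every $W$. Let $\Pi$ be the orthogonal projection of $\mathfrak k$ onto $\mathfrak h$. For $\eta\in\mathsf K(W')$ and $h\in\mathsf H(W)$,
$${\rm Im}(\Pi\eta,h)={\rm Im}(\eta,h)=0.$$
Hence $\Pi\,\mathsf K(W')\subset\mathsf H(W')\subset\mathsf K(W')$.

So $\Pi$ commutes with the Tomita operator of $\mathsf K(W')$. Being selfadjoint, it also commutes with the modular group $u_0(\Lambda_W(t))$. The boosts generate the Lorentz group, so $\mathfrak h$ is invariant under every $u_0(\Lambda)$. It is therefore invariant under $u_1(\Lambda)=u_0(\Lambda)^{-1}u(\Lambda)$.

Every $\psi\in\mathfrak h$ satisfies $\psi_0=G_1\big((ip\cdot q)^{-1}\psi_1\big)$. Applying this relation to $u_1(\Lambda)\psi$, we get
$$\|\psi_0\|\le\|(p\cdot\Lambda q)^{-1}\psi_1\|.$$
The right side tends to $0$ as $\Lambda\to\infty$, by dominated convergence. Thus $\psi_0=0$ for all $\psi\in\mathfrak h$. This is false, since $B_0v\ne0$ whenever $\int v\ne0$. So (iii) holds.

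The last assertion follows because a geometric action of the modular groups implies essential duality [5, Theorem 3.3]. ∎

**3.5 Remark.** The Hilbert space of this model is the Fock space over a single isolated mass shell, which has infinite multiplicity. So the finite multiplicity assumption in [22] cannot be replaced by energy nuclearity in the above form. We make no claim about the dependence of the nuclearity bound on the size of $\mathcal O$, which is prescribed in the original condition of [8].

## 4. Further results for nets with essential duality

We now modify the construction so as to keep essential duality. The components $\chi_k$ are placed on disjoint sets of masses, and the factors $(p\cdot q)^k$ are placed in unipotent matrices.

We use Kovrijkine's form of the Logvinenko-Sereda theorem [16]. Suppose $E\subset\mathbf R$ meets every interval of length $a$ in measure at least $\gamma a$. If $F\in L^2(\mathbf R)$ is entire of exponential type at most $r$, then
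$$\|F\|_{L^2(\mathbf R)}\le(C_0/\gamma)^{C_0(ar+1)}\|F\|_{L^2(E)},\tag{4.1}$$
with a universal constant $C_0$. By taking coordinates, the same holds for functions with values in a Hilbert space.

**4.1 Theorem.** *For every $d\ge3$ there is an additive net, covariant under $\mathcal P_+^\uparrow$, with a unique vacuum and a mass gap, which satisfies energy nuclearity, the split property and essential duality. It does not have the Bisognano-Wichmann property for any covariant representation of the Poincaré group.*

**Proof.** Partition $[0,1)$ into intervals $I_{k,i}$, $k\ge0$, $i=0,1,2$, of length at least $c(k+1)^{-2}$. Put $M_{k,i}=\bigcup_{n\ge1}(n+I_{k,i})$. Let
$$\mathfrak k=L^2\big(\{p\in V_+:p^2\ge1\}\times Q;\ \mathbf C^2\big),$$
with Lebesgue measure in $p$. Define $u_0,u_1,u$ and $\mathsf K(W)$ as before, now starting from the generalized free field with this measure. Again $\mathsf K(W)'=\mathsf K(W')$, with modular group $u_0(\Lambda_W(-2\pi t))$.

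Take $\chi_k$ as in (3.2), with $\mathbf R^2$-valued $v_j$, and put
$$\xi_k=c_k^3(p^2)^k\chi_k,\qquad\eta_k=(ip\cdot q)^k\xi_k.$$
With $m=\sqrt{p^2}$ and the matrix units $E_{12},E_{21}$, define
$$\psi=\begin{cases}\xi_k&\text{if }m\in M_{k,0},\\ \xi_k+E_{12}\eta_k&\text{if }m\in M_{k,1},\\ \xi_k+E_{21}\eta_k&\text{if }m\in M_{k,2}.\end{cases}$$
The norm of $\psi$ is finite, as before. Let $\mathsf H(\mathcal O)$ be the closure of the set of these vectors. By (S2), $\mathsf H(\mathcal O)\subset\mathsf K(W)$ for $\mathcal O\subset W$. So $\mathsf H$ is a local, covariant, additive net, and each $\mathsf H(\mathcal O)$ is cyclic in the common complex span. Let $\mathcal R$ be its second quantization.

*Nuclearity.* Let $\mathcal O=\mathcal O_r$. Each of the three expressions above is, for fixed $q$, the Fourier transform of a test function. Regard its Cauchy data as an even entire function of $m$, with values in square integrable functions of $q$.

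By (3.4) and $d^dp=m\,dm\,d\vec p/p_0$, the $L^2$ norm of this function over the corresponding set $M_{k,i}$ is at most $\|\psi\|$. Apply (4.1) with $E=M_{k,i}\cup-M_{k,i}$ and $a=4$, and subtract the first expression from the other two. We obtain
$$\int_{\mathbf R}\|\mathcal D_{\eta_k}(m)\|^2dm\le C(k+1)^N\|\psi\|^2.$$
Since the type is at most $r$, it follows that $\|\mathcal D_{\eta_k}(m)\|\le C(k+1)^Ne^{r|{\rm Im}\,m|}\|\psi\|$ for complex $m$.

This function has a zero of order at least $2k$ at $m=0$. The Schwarz lemma on the disc of radius $2m$, together with (3.5), gives
$$\|\eta_k(p,\cdot)\|_2\le C(k+1)^Np_0^2\,\min(1,4^{-k}e^{2rp_0})\,\|\psi\|.$$
On $M_{k,i}$ we have $|\psi|\le2|\eta_k|$. Using (3.3) and taking the supremum over $k$, we find
$$|\psi(p,q)|\le Cp_0^N(p\cdot q)^{-d}\|\psi\|.$$
As in Lemma 3.3, some negative power of $P_0$ is Hilbert-Schmidt on $\mathsf H(\mathcal O_r)$. Proposition 3.2(i) gives energy nuclearity and the split property.

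*The wedge subspaces.* We claim that $\mathsf H(W)=\mathsf K(W)$. Let $1_{k,i}$ be the characteristic function of $M_{k,i}$. By (S2), we may multiply the vectors of $\mathsf H(W)$ by $c_k^{-3}(p^2)^{-k}1_{k,i}$. Thus $\mathsf H(W)$ contains the vectors
$$1_{k,0}\,\chi_k,\qquad1_{k,1}\big(1+(ip\cdot q)^kE_{12}\big)\chi_k,\qquad1_{k,2}\big(1+(ip\cdot q)^kE_{21}\big)\chi_k,$$
whenever the $f_j$ are supported in $W$.

The operator $B_k$ is the convolution with a nonzero radial kernel of compact support. Its spherical transform is a nonzero entire function, so $B_k$ has dense range in $L^2(Q)$ by the Plancherel theorem [15]. Hence the vectors $\chi_k$ are dense in $\mathsf K(W)$. This settles the case $i=0$.

For $i=1$, first take $v_j$ with vanishing second component. This shows that $\mathsf H(W)$ contains the whole first component of $1_{k,1}\mathsf K(W)$. In particular it contains the terms $1_{k,1}(ip\cdot q)^kE_{12}\chi_k$. Subtracting them, we obtain $1_{k,1}\mathsf K(W)\subset\mathsf H(W)$. The case $i=2$ is symmetric, and summing over $k$ and $i$ proves the claim.

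By (S3), essential duality holds and
$$\Delta_W^{it}=\Gamma\big(u_0(\Lambda_W(-2\pi t))\big)\ne\Gamma\big(u(\Lambda_W(-2\pi t))\big),\qquad t\ne0.$$
A split net has only one covariant Poincaré representation leaving the vacuum invariant [5, Theorem 3.1]. So no other choice of $U$ restores the Bisognano-Wichmann property. ∎

**4.2 Remark.** In this model the modular groups permute the wedge algebras geometrically. Therefore, in [5, Theorem 3.3(ii)], geometric action on the double cone algebras cannot be weakened to geometric action on the wedge algebras. The dual net has the non-compact internal symmetry group $\Gamma(u_1)$, so it is not split. Whether the split property and Haag duality for double cones together imply (AM) remains open.
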